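\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Lag}{\mathcal{L}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ham}{\mathbf{H}}
\newcommand{\hh}{\mathfrak{h}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{con}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Edge universality for $\Ham$-Brownian line ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
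\maketitle

\begin{abstract}
Consider $N$ Brownian bridges on $[-N,N]$, with arbitrary ordered boundary data of size $O(N)$, in which consecutive lines interact through a convex Hamiltonian $\Ham$. The choice $\Ham(x)=e^x$ gives the Gibbs property of the KPZ line ensemble, while a general choice has no known exact solution. Under mild growth conditions on $\Ham$, we prove that the top lines converge to the Airy line ensemble near typical points where the limit shape is curved. In particular, the top line has Tracy--Widom fluctuations of order $N^{1/3}$, with a constant determined by the curvature. The main steps are an $L^1$ contraction estimate for the gaps and a covariance inequality that takes the place of uniform convexity.
\end{abstract}

\section{Introduction}

The KPZ line ensemble of Corwin and Hammond \cite{CH16} is an infinite family of random curves whose top curve is the narrow-wedge solution of the KPZ equation at a time $t$. Locally, it is a system of Brownian bridges reweighted by
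\begin{equation}\label{E:weight}
\exp\Big(-\sum_{j}\int \Ham\big(\Lag_{j+1}(x)-\Lag_j(x)\big)\,dx\Big),
\end{equation}
with $\Ham(x)=e^x$. After rescaling, it converges as $t\to\infty$ to the Airy line ensemble of \cite{PS,CH14}; see \cite{QS,Vir,Wu1,AH}. The exponential Hamiltonian is special. It is tied to the quantum Toda lattice \cite{OC}, and the proofs of this convergence start from exact formulas. KPZ universality predicts that the form of $\Ham$ should not matter, and that the boundary conditions should only affect the constants.

Dauvergne and Syed \cite{DS} recently located the high-index curves of the KPZ line ensemble. Their key identity, an integration by parts, relates the curvature of the lines to the mean forces between them, and it holds for general $\Ham$. Starting from this identity, we prove the universality prediction, at typical points, for the following class of Hamiltonians.

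\begin{defn}\label{D:adm}
A convex $C^2$ function $\Ham:\R\to[0,\infty)$ is \textbf{admissible} if, for some $\delta,C>0$, we have $\Ham''\le C(1+\Ham')$ on $\R$, and
\[
\Ham(-x)\le x^{-2-\delta},\qquad \Ham(x)\ge x^{2+\delta}\qquad\text{for all large }x.
\]
\end{defn}

Examples are $e^x$, $e^x+e^{2x}$ and $x_+^3$. An \textbf{ensemble} on $[a,b]$ is a family $\Lag=(\Lag_1,\dots,\Lag_N)$ of independent standard Brownian bridges with deterministic endpoints, reweighted by \eqref{E:weight}, where the sum is over $1\le j<N$.

Let $\A=(\A_i)_{i\in\N}$ be the stationary Airy line ensemble. The variable $\chi=\A_1(0)$ has the GUE Tracy--Widom law. For an ensemble $\Lag$, write $h_1=\E\Lag_1$, and for a location $y$ and a parameter $t>0$ set
\[
\Lag^{y,t}_i(x)=(2/t)^{1/3}\Big[\Lag_i\big(y+2^{1/3}t^{2/3}x\big)-h_1(y)-2^{1/3}t^{2/3}x\,h_1'(y)\Big]+x^2+\E\chi .
\]
Let $\mathsf d$ metrize convergence in law for the topology of uniform convergence on compact subsets of $\N\times\R$. The way we extend $\Lag^{y,t}$ outside its domain is irrelevant.

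\begin{thm}\label{T:main}
Fix an admissible $\Ham$ and $R>0$. For each $N$, let $\Lag$ be an ensemble of $N$ lines on $[-N,N]$ with
\begin{equation}\label{E:bdry}
RN\ge \Lag_1(\pm N)\ge\dots\ge\Lag_N(\pm N)\ge -RN .
\end{equation}
Suppose that $\hh_N(w):=N^{-1}\E\Lag_1(Nw)$ converges to a limit $\hh(w)$ for $w\in(-1,1)$. This always holds along a subsequence.
\begin{enumerate}[label=(\roman*),nosep]
\item The function $\hh$ is concave with locally Lipschitz derivative, and $-\hh_N''$ converges in $L^1_{\mathrm{loc}}(-1,1)$ to the curvature $\kappa:=-\hh''$.
\item Let $\mathcal C=\{w:\kappa(w)>0\}$. Then, in Lebesgue measure as a function of $w\in\mathcal C$,
\[
\mathsf d\big(\Lag^{Nw,\,N/\kappa(w)},\A\big)\longrightarrow0 .
\]
\item If all boundary gaps $\Lag_j(\pm N)-\Lag_{j+1}(\pm N)$ are at most $R$, then $\mathcal C$ has positive measure.
\end{enumerate}
\end{thm}

Thus near a typical curved point, the ensemble has the same scaling limit as the KPZ line ensemble with $t=N/\kappa(w)$. The one-point statement is as follows.

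\begin{cor}\label{C:TW}
In the setting of Theorem \ref{T:main}, in measure as functions of $w\in\mathcal C$,
\[
\Big(\frac{2\kappa(w)}{N}\Big)^{1/3}\big(\Lag_1(Nw)-\E\Lag_1(Nw)\big)\xrightarrow{\ d\ }\chi-\E\chi,
\qquad
\frac{\Var\Lag_1(Nw)}{N^{2/3}}\to\frac{\Var\chi}{(2\kappa(w))^{2/3}} .
\]
\end{cor}

We deduce Theorem \ref{T:main}(ii) from a criterion that applies at a prescribed point. It puts no condition on the boundary data, and its hypothesis involves only the \emph{mean} of the top line.

\begin{thm}\label{T:local}
Fix an admissible $\Ham$ and $\epsilon,\kappa>0$. For each $N$ (possibly along a subsequence), let $\Lag$ be any ensemble of $N$ lines on $[-N,N]$, and let $|y_N|\le(1-\epsilon)N$. Suppose that
\begin{equation}\label{E:flat}
\sup_{0<|z|\le N^{5/6}}\Big|\frac N{z^2}\big(h_1(y_N+z)-h_1(y_N)-zh_1'(y_N)\big)+\frac\kappa2\Big|\longrightarrow0 .
\end{equation}
Then $\Lag^{y_N,N/\kappa}\to\A$ in law, and all one-point moments converge.
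\end{thm}

\begin{remark}
Some curvature assumption is necessary. A top line that starts and ends far above the others is essentially a free bridge, with Gaussian fluctuations of order $N^{1/2}$. The exponent $2$ in the decay condition is also natural, since the potential $x^{-2}$ is invariant under Brownian scaling and so would survive in the limit. Brownian scaling preserves admissibility, so our results extend to $[-\tau N,\tau N]$ for any fixed $\tau>0$.
\end{remark}

\subsection{Why should the Hamiltonian not matter?}

The lines of these ensembles can be read as the steps of a crystal surface, with the top line bordering a facet. Near the facet the steps are far apart, so a short-range interaction should act there as a hard wall. This is the basis for the prediction of Airy statistics in \cite{FPS,Ste}. The difficulty is that the top line rests on $N$ other lines, which have gaps of order one and interact strongly. One must show that this bulk supports the edge smoothly, and that it shakes the edge by only $o(N^{1/3})$.

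Earlier results control the bulk through special structure. Determinantal or free-fermion structure is present for plane partitions \cite{FS}, lozenge tilings of polygons \cite{AH2}, and non-intersecting Brownian bridges \cite{Hua}. The recent works \cite{Lia,6V} on alternating sign matrices and the domain-wall six-vertex model treat models that are not determinantal but are still exactly solvable. Denisov, FitzGerald and Wachtel \cite{DFW} allow general ordered random walks, with the number of walks at most a small power of the number of steps. For general interactions, Dimitrov and Wu \cite{DW} prove tightness of a line ensemble assuming tightness and curvature of its top curve.

Aggarwal and Huang \cite{AH} showed that a Brownian Gibbsian line ensemble with an approximately parabolic top curve is the Airy line ensemble, up to an independent affine shift. In their introduction they ask whether the required tightness and curvature can be verified for general random surfaces. We do this for $\Ham$-Brownian ensembles, and we also show that the affine shift is deterministic. Their theorem and a law of large numbers for $\A$ are our only inputs from integrable probability. Theorem \ref{T:main} appears to be new even for $\Ham(x)=e^x$.

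\subsection{Pressure, contraction, and a proof sketch}

We call $p_j(x)=\E\,\Ham'(\Lag_{j+1}(x)-\Lag_j(x))$ the \textbf{pressure} on the $j$th gap. By the identity of \cite{DS}, $p_j$ is minus the second derivative of $\E(\Lag_1+\dots+\Lag_j)$. For the KPZ line ensemble, stationarity then gives $p_j=j/t$. We have no stationarity, and we replace it with three steps.

In Section \ref{S:apriori} we prove inequalities between pressures and mean gaps. They give $p_j\le Cj/N$ in the interior, for all boundary data. They also show that below a curved point, the top $k$ lines occupy a strip of width $O(k^{2/3}N^{1/3})$. This is an analogue of the on-scale estimates of \cite{AH}.

In Section \ref{S:compact} we show that $p_1$ does not oscillate on scales below $N$. We drive the ensemble and a translate of it by Langevin dynamics with the same noise, as in the work of Funaki and Spohn \cite{FuS}. An energy estimate shows that the forces in the two systems nearly agree in the bulk. The gaps also obey an $L^1$ contraction, or Kato inequality, which carries this agreement up to the first line.

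In Section \ref{S:cov} we bound the variance of the top line. For uniformly convex potentials one would use the Brascamp--Lieb inequality \cite{BL} or the Helffer--Sj\"ostrand representation \cite{HS}, and \cite{MP,Dar} treat fixed degenerate potentials. Here the interaction degenerates to a hard wall on the relevant scale. We use instead that monotonicity of the gaps survives conditioning, which gives a likelihood ratio ordering. As a result, covariances behave like voltages in a deterministic electrical network whose vertical conductances are roughly pressure divided by gap. The pressure also supplies a unit flow through this network with bounded energy. Section \ref{S:limit} then identifies the limit.

\subsection{Open problems}

Theorem \ref{T:main} allows an exceptional set of points, and we do not prove that convergence of the boundary data forces $\hh_N$ to converge along the full sequence. We expect the following stronger statement.

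\begin{con}
If the boundary gaps lie in $[0,R]$, then $\kappa$ is continuous and positive on $(-1,1)$, and the convergence in Theorem \ref{T:main}(ii) holds for every $w$.
\end{con}

Our monotonicity arguments use that the free lines are Gaussian. We do not know how to adapt them to other random walks.

\subsubsection*{Conventions}
An admissible $\Ham$ is fixed throughout. Constants $c,C>0$ may depend on $\Ham$ and on fixed parameters such as $R,\epsilon,\kappa$, but not on $N$, and they may differ between occurrences. We always take $N$ large. We write $x_\pm=\max(\pm x,0)$.

\section{Preliminaries}

\subsection{Gaps, pressures and dynamics}

Put $W(g)=\Ham(-g)$ and $P=-W'$. Both functions are nonnegative and nonincreasing. By convexity and admissibility,
\begin{equation}\label{E:WP}
\begin{gathered}
W(g)\le Cg^{-2}\quad\text{and}\quad P(g)\le Cg^{-3-\delta}\quad\text{for }g\ge1/2,\\
P(g)\ge c\,g_-^{1+\delta}-C\quad\text{and}\quad |P'(g)|\le C(1+P(g))\quad\text{for }g\in\R .
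\end{gathered}
\end{equation}
In particular, $P$ grows at most exponentially. For an ensemble $\Lag$ on $[a,b]$, define
\[
G_j=\Lag_j-\Lag_{j+1},\qquad h_i=\E\Lag_i,\qquad \bar h_k=\frac1k\sum_{i\le k}h_i,\qquad g_j=\E G_j,\qquad p_j=\E P(G_j),
\]
with the convention $P(G_0)=P(G_N)=0$. Given the values of $\Lag$ at the ends of a subinterval, its restriction to that subinterval is again an ensemble. Adding a common affine function to all lines also preserves the class of ensembles.

To \textbf{discretize} an ensemble, we replace the integral in \eqref{E:weight} by a Riemann sum over a dyadic mesh of $[a,b]$ with spacing $\sigma$. These weights are at most $1$ and converge pointwise as $\sigma\to0$. Hence the expectation of any variable that is integrable for the free bridges converges. On the mesh, the discretized ensemble is the invariant law of
\begin{equation}\label{E:langevin}
d\Lag_i(x)=\big[\Delta_\sigma\Lag_i(x)+P(G_i(x))-P(G_{i-1}(x))\big]d\tau+\sqrt{2/\sigma}\,dB_{i,x}(\tau).
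\end{equation}
Here $x$ runs over interior mesh points, $\Delta_\sigma f(x)=\sigma^{-2}(f(x+\sigma)-2f(x)+f(x-\sigma))$, and the $B_{i,x}$ are independent Brownian motions. This is Langevin dynamics for a strongly convex energy. So every solution converges in law to equilibrium, and there is a stationary solution that is a function of the noise.

In equilibrium the drift has mean zero. Letting $\sigma\to0$, we recover the case $F=1$ of \cite[Theorem 3.1]{DS}:
\begin{equation}\label{E:force}
-h_i''=p_i-p_{i-1},\qquad -\bar h_k''=p_k/k .
\end{equation}
The pressures are continuous, so the $h_i$ are $C^2$. Each $\bar h_k$ is concave.

\subsection{Key inputs}

\subsubsection{Log-concavity}

An ensemble, discretized or not, is a log-concave tilt of a Gaussian measure. The use of this fact for line ensembles was developed by Wu \cite{Wu2}. By Pr\'ekopa's theorem \cite{Pre}, every finite linear combination $Y$ of its values has a log-concave law. Any such law satisfies \cite{LV}
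\begin{equation}\label{E:lc}
\prob(Y\ge\E Y)\ge1/e,\qquad \prob(|Y|>r\,\E|Y|)\le Ce^{-cr}\quad(r>0),
\end{equation}
with universal constants. We also use three standard facts. Log-concavity passes to weak limits. A log-concave law on $\R$ is either a point mass or has a density. A tight family of log-concave laws has bounded moments of every order.

Harg\'e's inequality \cite{Har} states that $\E\Phi(\Lag-\E\Lag)\le\E\Phi(B-\E B)$ for convex $\Phi$, where $B$ denotes the free bridges. Writing $\hat\Lag=\Lag-\E\Lag$, we get for every interval $I\subset[a,b]$ and every $m\ge1$,
\begin{equation}\label{E:harge}
\Var\Lag_i(x)\le b-a,\quad \Var(\Lag_i(x)-\Lag_i(z))\le|x-z|,\quad
\E\sup_{x,z\in I}|\hat\Lag_i(x)-\hat\Lag_i(z)|^m\le C_m|I|^{m/2}.
\end{equation}

\subsubsection{Monotonicity of gaps}

The next two lemmas are proved in Appendix \ref{S:app}. The first is a version, for convex Hamiltonians, of the gap monotonicity that Aggarwal and Huang \cite{AH} found for non-intersecting bridges.

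\begin{lemma}\label{L:mono}
Consider two discretized ensembles on the same mesh, and suppose that each boundary gap of the second is at least the corresponding gap of the first. Then the gaps of the second stochastically dominate those of the first on the mesh. This remains true if, for interior mesh points $x,y$, we tilt the second by $e^{\theta\Lag_1(y)}$ with $\theta\ge0$, and if we condition both on the same event $\{s\le G_j(x)\le s'\}$ with $s<s'$.
\end{lemma}

Letting $\sigma\to0$, we see that increasing the boundary gaps of an ensemble increases every $g_j(x)$ and decreases every $p_j(x)$. The second lemma says that small gaps force a large pressure. Let $\varphi(z)=\E(z+Z)_-$ for a standard normal $Z$. This function is positive, decreasing and convex.

\begin{lemma}\label{L:lower}
For any ensemble on an interval containing $[x-\ell,x+\ell]$,
\[
\int(\ell-|z-x|)_+\,p_j(z)\,dz+\E\,G_j(x)_-\ \ge\ \sqrt\ell\,\varphi\Big(\frac{g_j(x-\ell)+g_j(x+\ell)}{2\sqrt\ell}\Big).
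\]
\end{lemma}

\subsubsection{The Airy line ensemble}

An $(\N\times\R)$-indexed line ensemble has the \textbf{Brownian Gibbs property} if it is strictly ordered and the following holds for all $k$ and $a<b$. Given everything else, the top $k$ lines on $[a,b]$ are standard Brownian bridges conditioned to avoid each other and line $k+1$. For $\kappa>0$, set
\[
\mathcal S^\kappa_i(x)=(2\kappa)^{-1/3}\A_i(2^{-1/3}\kappa^{2/3}x)-\kappa x^2/2 .
\]
The following theorem is stated in \cite{AH} for $\kappa=\sqrt2$. The general case follows by Brownian scaling.

\begin{thm}[Theorem 2.9 of \cite{AH}]\label{T:AH}
Let $\K$ have the Brownian Gibbs property. Suppose that for every $\epsilon>0$ there is a constant $K$ such that $\prob(|\K_1(x)+\kappa x^2/2|\le\epsilon x^2+K)\ge1-\epsilon$ for all $x$. Then $\K$ has the law of $(\mathcal S^\kappa_i(x)+\xi_0+\xi_1x)_{i,x}$ for some pair $(\xi_0,\xi_1)$ independent of $\mathcal S^\kappa$.
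\end{thm}

We also use that, by \cite[Theorem 1.6]{DV},
\begin{equation}\label{E:rigid}
\A_k(0)+(3\pi k/2)^{2/3}\to0\quad\text{in probability as }k\to\infty .
\end{equation}

\section{Pressure and mean heights}\label{S:apriori}

All estimates in this section concern means. We begin with a counterpart of Lemma \ref{L:lower}, which says that large gaps carry little pressure.

\begin{lemma}\label{L:upper}
For any ensemble on $[a,b]$, any interval $I\subset[a,b]$ and any $\beta\ge1$,
\[
\int_I(g_j-\beta)_+\,p_j\le C(1+|I|\beta^{-2}).
\]
\end{lemma}

\begin{proof}
By subdividing, we may assume that $|I|\le c\beta^2$ for a small constant $c$. Let $f=(g_j-\beta)_+\mathbf 1_I$ and
\[
F(\alpha)=-\log\E\exp\Big(-\int\big[W(G_j-\alpha f)-W(G_j)\big]\Big).
\]
Up to an additive constant, $F$ is minus the logarithm of a partition function whose energy is jointly convex in $(\Lag,\alpha)$. So $F$ is convex, by Pr\'ekopa's theorem and discretization. Since $F(0)=0$, we get $\int fp_j=F'(0)\le F(1)$.

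Let $E$ be the event that $G_j\ge g_j-\beta/2$ on $I$. By \eqref{E:lc} at one point of $I$ and by \eqref{E:harge}, we have $\prob(E)\ge1/e-C|I|^{1/2}/\beta\ge1/4$. On $E$ we have $G_j-f\ge\beta/2$ wherever $f>0$. Hence $F(1)\le\log4+|I|W(\beta/2)\le C$.
\end{proof}

Next we bound how far $k$ lines can push the top line. The idea of repeatedly reducing the number of lines also appears in \cite[Section 4]{DS}.

\begin{lemma}\label{L:barrier}
Let $I\subset[a,b]$ be an interval of length $\ell$, let $1\le k\le N$, and let $A$ be an affine function. Suppose that $h_1,\dots,h_k\le A$ at both ends of $I$, and that either $k=N$ or $h_{k+1}\le A$ on $I$. Then $h_1\le A+C(k+\sqrt{k\ell})$ on $I$.
\end{lemma}

\begin{proof}
Let $\beta=\max(1,\sqrt{\ell/k})$. Put $f_i=(h_i-A-\beta(k+1-i))_+$ for $i\le k$, and $f_{k+1}=0$. These functions vanish at the ends of $I$. We have $f_j-f_{j+1}\le(g_j-\beta)_+$ for $j\le\min(k,N-1)$, and $p_N=0$. Multiplying \eqref{E:force} by $f_i$ and applying Lemma \ref{L:upper} gives
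\[
\sum_{i\le k}\int_I(f_i')^2=\sum_{j\le k}\int_Ip_j(f_j-f_{j+1})\le Ck(1+\ell\beta^{-2})\le Ck^2 .
\]
So some $i\le\lceil k/2\rceil$ has $\int_I(f_i')^2\le Ck$, and therefore $f_i\le C\sqrt{k\ell}$. For this $i$ we have $h_i\le A+C(k+\sqrt{k\ell})$ on $I$. If $i>1$, we repeat the argument with this new affine function and with $i-1\le k/2$ in place of $k$. The increments are bounded by a geometric series.
\end{proof}

We can now prove interior estimates that do not depend on the boundary data.

\begin{prop}\label{P:interior}
Fix $\epsilon>0$. For every ensemble of $N$ lines on $[-N,N]$ and every $|x|\le(1-\epsilon)N$:
\begin{enumerate}[label=(\alph*),nosep]
\item $p_j(x)\le Cj/N$ and $\E\,G_j(x)_-\le C$ for all $j$;
\item $g_j(x)\ge c(N/j)^{1/3}$ for all $j\le cN$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Let $T=\epsilon N/2$ and $r\ge0$. Consider the reference ensemble of $N$ lines on $[-T,T]$ whose boundary gaps all equal $-r$ and whose boundary heights sum to zero at each end. We mark its means with a superscript $r$. We first bound its average pressure uniformly in $r$, by an argument of Keller--Osserman type.

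When $r=0$, symmetry and Lemma \ref{L:barrier} give $\sum_jg^0_j=2h^0_1\le CN$. By Lemma \ref{L:mono}, $\sum_jg_j^r\le CN$ for all $r$. Since $\sum_ih_i^r=0$, it follows that
\[
|\bar h^r_k|\le\sum_j|g^r_j|\le CN+2\sum_j(g^r_j)_- .
\]
Choose a smooth function $\psi:\R\to[0,1]$ that is supported in $[-1,1]$ and equals $1$ on $[-1/2,1/2]$. Let $\eta(x)=\psi(x/T)^{2+2/\delta}$, so that $|\eta''|\le CN^{-2}\eta^{1/(1+\delta)}$. Set
\[
\Lambda=N^{-2}\sum_j\int\eta^{1/(1+\delta)}(g^r_j)_- .
\]
By \eqref{E:force}, $\int\eta p^r_k=-k\int\eta''\bar h^r_k\le Ck(1+\Lambda)$. By \eqref{E:WP} and Jensen's inequality, $p^r_k\ge c(g^r_k)_-^{1+\delta}-C$. Summing over $k$ and using H\"older's inequality, we get $c\Lambda^{1+\delta}\le C(1+\Lambda)$. Hence $\Lambda\le C$. So for every $k$ and $r$ there is a point $|z|\le T/2$ with $p^r_k(z)\le Ck/N$.

Now return to the given ensemble. Condition on its values at the ends of $[x-z-T,x-z+T]\subset[-N,N]$. If all gaps at these two points are at least $-r$, then by Lemma \ref{L:mono} the conditional expectation of $P(G_k(x))$ is at most $p^r_k(z)$. Therefore
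\[
\E\big[P(G_k(x))\,;\ G_j\ge-r\text{ on }[-N,N]\text{ for all }j\big]\le Ck/N .
\]
Letting $r\to\infty$ gives the bound on $p_k$. The bound on $\E\,G_k(x)_-$ then follows from \eqref{E:WP}.

(b) Put $g_*=(N/j)^{1/3}$ and $\ell=\theta^2g_*^2$, where $\theta>0$ is a small constant. Apply (a) with $\epsilon/2$. It bounds the left side in Lemma \ref{L:lower} by $C\theta^4g_*+C$. It also gives $g_j''=p_{j-1}-2p_j+p_{j+1}\le Cj/N$, so that
\[
\tfrac12\big(g_j(x-\ell)+g_j(x+\ell)\big)\le g_j(x)+C\theta^4g_* .
\]
If $g_j(x)\le\theta g_*/2$ and $\theta$ is small, the right side in Lemma \ref{L:lower} is therefore at least $\varphi(1)\theta g_*$. This is a contradiction when $\theta$ is small and $g_*$ is large.
\end{proof}

In particular, the top $cN$ mean curves are ordered in the interior. The next lemma shows that the top line can be curved only if many lines lie close below it.

\begin{lemma}\label{L:depth}
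Fix $\epsilon,\kappa>0$, and consider an ensemble of $N$ lines on $[-N,N]$. Suppose that $|y|+2\ell\le(1-\epsilon)N$ and
\[
2h_1(y)-h_1(y-\ell)-h_1(y+\ell)\ge\kappa\ell^2/N .
\]
Then for $1\le k\le c\ell^3/N^2$ we have $h_1-h_{k+1}\le C\ell^2/N$ on $I=[y-\ell,y+\ell]$.
\end{lemma}

\begin{proof}
Let $A$ be the chord of $h_1$ over $I$. Then $h_1(y)-A(y)\ge\kappa\ell^2/(2N)$, and Proposition \ref{P:interior} gives $h_1-A\le C\ell^2/N$ on $I$. Also $k+\sqrt{k\ell}\le(c+\sqrt c)\ell^2/N$. So for small $c$, the conclusion of Lemma \ref{L:barrier} with $2k$ lines fails. Its hypothesis at the ends of $I$ holds because the means are ordered. Hence $h_{2k+1}(x_0)>A(x_0)$ for some $x_0\in I$.

The function $\Psi=h_1-\bar h_{2k+1}$ therefore satisfies $\Psi(x_0)\le C\ell^2/N$. On $[y-2\ell,y+2\ell]$ it is nonnegative, and $|\Psi''|\le C/N$ by \eqref{E:force} and Proposition \ref{P:interior}. From $\Psi(x_0\pm\ell)\ge0$ we get $\ell|\Psi'(x_0)|\le C\ell^2/N$. Taylor's formula then gives $\Psi\le C\ell^2/N$ on $I$. Finally, $h_1-h_{k+1}\le2\Psi$ by the ordering.
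\end{proof}

Our last estimate is global. Let $l_i$ be the affine function that agrees with $\Lag_i$ at $\pm N$.

\begin{lemma}\label{L:energy}
Under \eqref{E:bdry}, we have $\sum_i\int(h_i'-l_i')^2\le CN^2$. Consequently, $\sum_i\int(h_i')^2\le CN^2$.
\end{lemma}

\begin{proof}
With probability at least $e^{-CN^2}$, every free bridge stays within distance $1$ of its $l_i$. On this event all gaps are at least $-2$. So the expectation of the weight \eqref{E:weight} is at least $e^{-CN^2}$, and the density of $\Lag$ with respect to the free bridges is at most $e^{CN^2}$.

Let $S=\sum_i\int(h_i'-l_i')^2$ and $Y=-\sum_i\int h_i''(\Lag_i-l_i)$. Then $\E Y=S$, while for the free bridges $Y$ is a centered Gaussian with variance $S$. By Jensen's inequality, $S\le\log\E e^Y\le CN^2+S/2$.
\end{proof}

\section{Compactness of the curvature}\label{S:compact}

In this section we prove parts (i) and (iii) of Theorem \ref{T:main}. The main estimate compares the top pressure with its translate. Given $s\in\R$, a tilde denotes translation by $s$, so that $\tilde p_j(x)=p_j(x+s)$.

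\begin{lemma}\label{L:kato}
Consider an ensemble of $N$ lines on $[-N,N]$. Let $\eta\ge0$ be smooth, with compact support in $(-N,N)\cap(-N-s,N-s)$. For $1\le k<N/2$ and $\theta\in(0,1)$,
\begin{align*}
\int\eta\,|p_1-\tilde p_1|\le{}&\sum_{j\le2k}\int|\eta''|\big(\E|G_j|+\E|\tilde G_j|\big)
+\frac C{\theta k^2}\sum_{i\le N}\int|\eta''|\big((h_i-\tilde h_i)^2+N\big)\\
&+\frac{C\theta}{k^2}\sum_{j\le2k}\int\eta\,(1+p_j+\tilde p_j).
\end{align*}
\end{lemma}

\begin{proof}
By continuity we may assume that $s/N$ is a dyadic rational. Discretize, so that the meshes of the ensemble and of its translate match. Run the stationary solutions $\Lag$ and $\tilde\Lag$ of \eqref{E:langevin} for the two systems, with the same noise at common mesh points. Put
\[
d_i=\Lag_i-\tilde\Lag_i,\qquad v_j=G_j-\tilde G_j,\qquad D_j=P(G_j)-P(\tilde G_j),\qquad Q_j=\E|D_j| .
\]
Since $P$ is nonincreasing, $D_jv_j\le0$. At common interior points the noise cancels, so
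\[
\partial_\tau d_i=\Delta_\sigma d_i+D_i-D_{i-1},\qquad
\partial_\tau v_j=\Delta_\sigma v_j+2D_j-D_{j-1}-D_{j+1}.
\]
It follows that for almost every $\tau$,
\[
\partial_\tau\sum_id_i^2\le\Delta_\sigma\sum_id_i^2-2\sum_j|D_jv_j|,\qquad
\partial_\tau|v_j|\le\Delta_\sigma|v_j|+|D_{j-1}|-2|D_j|+|D_{j+1}| .
\]
By stationarity, the left sides have mean zero. Hence
\begin{equation}\label{E:two}
2\sum_j\E|D_jv_j|\le\Delta_\sigma\sum_i\E d_i^2,\qquad
0\le\Delta_\sigma\E|v_j|+Q_{j-1}-2Q_j+Q_{j+1}.
\end{equation}
Multiply the second inequality by $1-j/m$ and sum over $1\le j<m$. Since $Q_0=0$, we get
\begin{equation}\label{E:Q1}
|p_1-\tilde p_1|\le Q_1\le\frac{Q_m}m+\Delta_\sigma\sum_{j<m}\Big(1-\frac jm\Big)\E|v_j| .
\end{equation}
Next, we separate the cases $|v_m|\ge\theta$ and $|v_m|<\theta$, and use $|P'|\le C(1+P)$ in the second case. This gives
\begin{equation}\label{E:Qm}
Q_m\le\theta^{-1}\E|D_mv_m|+C\theta(1+p_m+\tilde p_m).
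\end{equation}
Average \eqref{E:Q1} over $k<m\le2k$, and insert \eqref{E:Qm} and the first inequality in \eqref{E:two}. Then multiply by $\sigma\eta$, sum over the mesh, and move $\Delta_\sigma$ onto $\eta$. We have $\E|v_j|\le\E|G_j|+\E|\tilde G_j|$, and \eqref{E:harge} gives $\E d_i^2\le C((h_i-\tilde h_i)^2+N)$. The resulting bound involves only the two marginal laws, so we may let $\sigma\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(i)]
The functions $\hh_N$ are concave. They are at least $-R$, and they are at most $C$ by Lemma \ref{L:barrier}. So subsequential limits exist, and convergence is locally uniform. By Proposition \ref{P:interior}, the functions $\kappa_N(w):=-\hh_N''(w)=Np_1(Nw)$ are locally uniformly bounded. Hence $\hh'$ is locally Lipschitz, and $\kappa_N\to\kappa$ weak-$*$ on compact sets.

Fix a Lebesgue point $w$ of $\kappa$ with $\kappa(w)>0$, and let $\omega\in(0,1)$. The constants below may depend on $w$, but not on $\omega$ or on the parameters introduced next. If $\rho>0$ is small enough, then for all $|w'-w|\le2\rho$,
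\[
2\hh(w')-\hh(w'-\omega\rho)-\hh(w'+\omega\rho)\ge\tfrac34\kappa(w)(\omega\rho)^2 .
\]
So for large $N$, Lemma \ref{L:depth} applies with the constant $\kappa(w)/2$ and with $\ell=\omega\rho N$, at every point $y$ with $|y-Nw|\le2\rho N$. Choose $\alpha>0$ small in terms of $\omega$ and $\rho$, and let $k=\lfloor\alpha N\rfloor$. At all such $y$,
\[
\sum_{j\le2k}\E|G_j(y)|\le h_1(y)-h_{2k+1}(y)+Ck\le C\omega^2\rho^2N .
\]

Let $J=[w-\rho/2,w+\rho/2]$. Take $0\le\eta\le1$ equal to $1$ on $NJ$, supported within distance $\rho N$ of $Nw$, and with $|\eta''|\le C(\rho N)^{-2}$. Let $s=vN$ with $|v|\le\rho$. By Lemma \ref{L:energy}, $\sum_i\int(h_i-\tilde h_i)^2\le Cs^2N^2$. Lemma \ref{L:kato} now gives
\[
\int_J|\kappa_N(\cdot+v)-\kappa_N|\le C\omega^2\rho+\frac{C(v^2+N^{-1})}{\theta\alpha^2\rho^2}+\frac{C\theta}\alpha .
\]
Average this over $v\in[0,v_0]$. The corresponding local averages of $\kappa_N$ converge boundedly to those of $\kappa$, and the latter tend to $\kappa$ in $L^1(J)$ as $v_0\to0$. Letting $N\to\infty$, then $v_0\to0$, and then $\theta\to0$, we obtain
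\begin{equation}\label{E:dens}
\limsup_{N\to\infty}\frac1\rho\int_J|\kappa_N-\kappa|\le C\omega^2\qquad\text{for all sufficiently small }\rho .
\end{equation}
Let $f$ be any subsequential local weak-$*$ limit of $|\kappa_N-\kappa|$. Since $\omega$ was arbitrary, \eqref{E:dens} shows that $f=0$ almost everywhere on $\{\kappa>0\}$. Also $f\le2\kappa$, because $\kappa_N\ge0$. So $f=0$ almost everywhere, which proves convergence in $L^1_{\mathrm{loc}}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(iii)]
By part (i), it suffices to show that $\hh$ is not affine. After subtracting $l_1$ from all lines and passing to a subsequence, we may assume that $-Ri\le\Lag_i(\pm N)\le0$ for all $i$. Let $k=\lfloor\alpha N\rfloor$ with $\alpha$ small.

By concavity, $\bar h_k\ge-Rk$. By Proposition \ref{P:interior}(b), $h_1(0)-\bar h_k(0)\ge ck^{2/3}N^{1/3}$. So $\hh(0)\ge c\alpha^{2/3}-R\alpha$, which is positive for small $\alpha$.

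By Lemma \ref{L:energy}, some $i\le k$ has $\int(h_i'-l_i')^2\le CN/\alpha$. For this $i$,
\[
h_i(x)\le C\sqrt{N(N-x)/\alpha}\le C\alpha^{1/2}N+C\alpha^{-3/2}(N-x)\qquad\text{on }[-N,N].
\]
The right side is affine and nonnegative. By Lemma \ref{L:barrier}, the same bound holds for $h_1$ with a larger $C$. Since $\alpha$ is arbitrary, $\limsup_{w\uparrow1}\hh(w)\le0$. The same holds at $-1$, so $\hh$ is not affine.
\end{proof}

\section{Covariances with the top line}\label{S:cov}

\subsection{A covariance inequality}

Consider any ensemble on $[a,b]$, and fix $y\in(a,b)$. Let $X=\Lag_1(y)$ and $V=\Var X$, and define
\[
u_i(x)=\Cov(\Lag_i(x),X),\qquad\gamma_j=u_j-u_{j+1},\qquad q_j(x)=-\Cov(P(G_j(x)),X).
\]
One can think of $u$ as a voltage, and of $q_j$ as the current from line $j$ to line $j+1$. Inequality \eqref{E:key} below says that, up to error terms, the conductance $q_j/\gamma_j$ is at least of order $p_j/\E|G_j|$.

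\begin{prop}\label{P:cov}
We have $q_j\ge0$ and $V\ge u_1\ge\dots\ge u_N\ge0$, and
\begin{equation}\label{E:dirichlet}
\sum_i\int(u_i')^2+\sum_j\int q_j\gamma_j=V .
\end{equation}
Moreover, there are universal constants such that, at every point of $(a,b)$ and for every $r\ge1$,
\begin{equation}\label{E:key}
p_j\gamma_j\le C\big(r\,p_j\,\E|G_j|\;q_j\gamma_j\big)^{1/2}+CP(g_j)\gamma_j+Ce^{-cr}p_j\,\E|G_j|\,V^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
We first prove \eqref{E:key} and the bounds $\gamma_j,q_j\ge0$. It suffices to do so for a discretized ensemble at interior mesh points $x,y$, since the inequalities pass to the limit and extend by continuity. We drop $j$ and $x$ from the notation.

\emph{Step 1: the function $m(s)=\E[X\mid G=s]$ is nondecreasing.} Condition on $G\in[s,s']$, tilt by $e^{\theta X}$, and differentiate at $\theta=0$. By Lemma \ref{L:mono}, $X$ has nonnegative conditional covariance with $\mathbf 1(G>s'')$ for each $s''\in(s,s')$. Equivalently,
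\[
\E\big[m(G)\mid G\in[s,s'']\big]\le\E\big[m(G)\mid G\in[s'',s']\big].
\]
The function $m$ is continuous, and $G$ has a positive density. Shrinking either interval to a point shows that the conditional mean of $m(G)$ on any interval is at least the value of $m$ at its left end, and at most the value at its right end. So $m$ is nondecreasing. (This is the classical link between conditional stochastic order and likelihood ratio order; see \cite{Whi}.)

For a monotone function $F$ of at most exponential growth, we can therefore write
\begin{equation}\label{E:hoef}
\Cov(F(G),X)=\int\Big(\E[F(G)\mid G>s]-\E[F(G)\mid G\le s]\Big)\,\mu(ds),
\end{equation}
where $\mu(ds)=\prob(G>s)\prob(G\le s)\,dm(s)$ is a nonnegative measure. In particular, $\gamma,q\ge0$.

\emph{Step 2: for every $s$,}
\begin{equation}\label{E:split}
\E[P(G)\mid G\le s]-\E[P(G)\mid G>s]\ge p/e-P(g).
\end{equation}
The left side is nonnegative, so we may assume that the right side is positive. If $s\ge g$, the first expectation is at least $p$ and the second is at most $P(g)$. If $s<g$, the second expectation is at most $p$. The first is at least
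\[
\E[P(G)\mid G\le g]\ge\frac{p-P(g)}{\prob(G\le g)}\ge\frac{p-P(g)}{1-1/e},
\]
where we used \eqref{E:lc}. In both cases \eqref{E:split} follows.

\emph{Step 3: truncation.} Let $f(s)$ be the point of $[-r\E|G|,r\E|G|]$ nearest to $s$. Write $\gamma=\gamma'+\gamma''$, where $\gamma'=\Cov(f(G),X)$. Both $f(s)$ and $s-f(s)$ are nondecreasing, so $\gamma',\gamma''\ge0$. By \eqref{E:lc} and the Cauchy--Schwarz inequality, $\gamma''\le Ce^{-cr}\E|G|\,V^{1/2}$.

If $p\le2eP(g)$, then \eqref{E:key} is immediate. Otherwise, \eqref{E:hoef} and \eqref{E:split} give $q\ge p\,\mu(\R)/(2e)$, while \eqref{E:hoef} gives $\gamma'\le2r\E|G|\,\mu(\R)$. Hence $p\gamma'\le4er\E|G|\,q$, and so $(p\gamma')^2\le4er\,p\,\E|G|\,q\gamma$. This proves \eqref{E:key}.

\emph{Step 4: the energy identity.} Tilting by $e^{\theta X}$ adds $\theta\delta_y$ to the right side of \eqref{E:force} for $h_1$. Differentiating at $\theta=0$ gives
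\[
-u_i''=\delta_y\mathbf 1(i=1)-q_i+q_{i-1},\qquad u_i(a)=u_i(b)=0,
\]
with $q_0=q_N=0$. Multiplying by $u_i$, integrating and summing gives \eqref{E:dirichlet}. The function $u_N$ is concave, so $u_N\ge0$. The function $u_1$ is convex on each side of $y$, so $u_1\le u_1(y)=V$.
\end{proof}

\subsection{The variance at a curved point}\label{S:var}

From now on we assume the hypotheses of Theorem \ref{T:local}, and we rescale by setting
\[
\K^N_i(x)=N^{-1/3}\big[\Lag_i(y_N+N^{2/3}x)-h_1(y_N)-N^{2/3}x\,h_1'(y_N)\big].
\]
This is an ensemble on an interval of length $2N^{1/3}$, with potential $W_N(g)=N^{2/3}W(N^{1/3}g)$. Until the proof of Theorem \ref{T:local} is complete, the symbols $G_j,h_i,g_j,p_j,P$ refer to $\K^N$. We take $X=\K^N_1(0)$ in Proposition \ref{P:cov}.

For $|x|\le N^{1/6}$ and $j\le N^{1/2}$, Proposition \ref{P:interior} and \eqref{E:WP} give
\begin{equation}\label{E:scaled}
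p_j\le Cj,\quad g_j\ge cj^{-1/3},\quad\E(G_j)_-\le CN^{-1/3},\quad\E|G_j|\le Cg_j,\quad P(g_j)\le Cj(j/N)^{\delta/3}.
\end{equation}
By \eqref{E:flat}, we have $-\kappa x^2\le h_1(x)\le-\kappa x^2/4$ for $|x|\le N^{1/6}$. Now apply Lemma \ref{L:depth} at the rescaled length $\ell=C'k^{1/3}$, with $C'$ large. For every fixed $A\ge1$ and all $k\le N^{2/5}$, it gives
\begin{equation}\label{E:strip}
0\ge h_1\ge\dots\ge h_{4k+1}\ge-C_Ak^{2/3}\qquad\text{on }[-Ak^{1/3},Ak^{1/3}].
\end{equation}

\begin{prop}\label{P:var}
We have $V\le C$. Moreover, there is a constant $A$ such that for every power of two $k\le N^{2/5}$,
\[
\min_{|x|\le Ak^{1/3}}u_k(x)\le C(k^{-1/4}+N^{-c}).
\]
\end{prop}

\begin{proof}
We use Thomson's principle, with a flow that crosses each gap in proportion to the pressure. Let $M$ be the largest power of two not exceeding $N^{2/5}$. For $j\le M$, define
\[
\Theta_j(x)=\min\big(1,\;j^{-1/3}(\bar h_j'(x))_-\big).
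\]
Since $\bar h_j$ is concave, $\Theta_j$ is nondecreasing. By \eqref{E:force},
\begin{equation}\label{E:theta}
0\le\Theta_j'\le j^{-4/3}p_j .
\end{equation}
We have $\bar h_j(0)\ge-C_1j^{2/3}$ by \eqref{E:strip}, and $\bar h_j(x)\le h_1(x)\le-\kappa x^2/4$ for $|x|\le N^{1/6}$. So if $A$ is a large constant, concavity gives
\[
\bar h_j'(-Aj^{1/3})\ge0,\qquad\bar h_j'(Aj^{1/3})\le-j^{1/3}.
\]
Thus $\Theta_j'$ is a probability density supported in $[-Aj^{1/3},Aj^{1/3}]$. Put $a_j=\int u_j\Theta_j'$. Integration by parts gives
\begin{equation}\label{E:tele}
a_j-a_{j+1}=\int\gamma_j\Theta_j'+\int u_{j+1}'(\Theta_{j+1}-\Theta_j).
\end{equation}
We sum this over $k\le j<2k$, where $k<M$ is a power of two. All integrands vanish outside $J=[-2Ak^{1/3},2Ak^{1/3}]$. On the doubled interval $2J$, \eqref{E:strip} gives $|h_i|\le Ck^{2/3}$ for $i\le4k+1$, and $\sum_{j\le4k}g_j\le Ck^{2/3}$.

\emph{Vertical terms.} By \eqref{E:scaled}, $\sum_{k\le j<2k}\int_Jp_j\E|G_j|\le Ck^2$. Also $\sum_j\gamma_j\le V$ at every point. Apply \eqref{E:theta}, then \eqref{E:key} with $r=k^{1/6}$, and then the Cauchy--Schwarz inequality with \eqref{E:dirichlet}. This gives
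\begin{align*}
\sum_{k\le j<2k}\int\gamma_j\Theta_j'
&\le Ck^{-4/3}\Big[(rk^2V)^{1/2}+k(k/N)^{\delta/3}|J|V+e^{-cr}k^2V^{1/2}\Big]\\
&\le Ck^{-1/4}V^{1/2}+C(k/N)^{\delta/3}V .
\end{align*}

\emph{Horizontal terms.} Let $0\le\eta\le1$ equal $1$ on $J$ and vanish outside $2J$, with $|\eta''|\le Ck^{-2/3}$. Let $\theta_i=(1-i/(4k))_+$. By \eqref{E:force},
\[
\sum_i\theta_i\int\eta(h_i')^2=\frac12\sum_i\theta_i\int\eta''h_i^2+\sum_{j<4k}\int\eta\,p_j(\theta_jh_j-\theta_{j+1}h_{j+1})\le Ck^2 .
\]
In the last step we used $p_j\le Ck$ and $|\theta_jh_j-\theta_{j+1}h_{j+1}|\le g_j+|h_{j+1}|/(4k)$. Hence $\sum_{i\le2k}\int_J(h_i')^2\le Ck^2$.

By concavity, $|\bar h_j'|\le Ck^{1/3}$ on $J$ for $j\le2k$. Since $\bar h_{j+1}-\bar h_j=(h_{j+1}-\bar h_j)/(j+1)$, we have
\[
|\Theta_{j+1}-\Theta_j|\le Ck^{-4/3}\big(|h_{j+1}'|+k^{1/3}\big)\qquad\text{on }J,\quad k\le j<2k .
\]
So $\sum_{k\le j<2k}\int(\Theta_{j+1}-\Theta_j)^2\le Ck^{-2/3}$. By \eqref{E:dirichlet}, the second terms in \eqref{E:tele} sum to at most $Ck^{-1/3}V^{1/2}$.

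\emph{Conclusion.} By \eqref{E:dirichlet}, some $i\le M$ has $\int(u_i')^2\le V/M$. Since $u_i$ vanishes at the boundary, we have everywhere
\[
u_M\le u_i\le(2N^{1/3}V/M)^{1/2}\le CN^{-1/30}V^{1/2}.
\]
The same bound holds for $a_M$. Summing over the blocks, we get for every power of two $k\le M$,
\begin{equation}\label{E:ak}
a_k\le C(k^{-1/4}+N^{-1/30})V^{1/2}+CN^{-\delta/5}V .
\end{equation}
Finally, \eqref{E:dirichlet} gives $V=u_1(0)\le a_1+(AV)^{1/2}$. Together with \eqref{E:ak} for $k=1$, this shows that $V\le C$ for large $N$. The second claim now follows from \eqref{E:ak}.
\end{proof}

\section{Convergence to the Airy line ensemble}\label{S:limit}

\begin{proof}[Proof of Theorem \ref{T:local}]
We keep the notation of Section \ref{S:var}. It suffices to show that $\K^N$ converges to $\mathcal S^\kappa-\E\mathcal S^\kappa_1(0)$ in law, together with its one-point moments.

\emph{Tightness.} Fix $i$. By \eqref{E:force}, \eqref{E:scaled} and \eqref{E:strip}, the functions $h_i$ and $h_i''$ are locally bounded, uniformly in $N$. By Proposition \ref{P:var} and the bounds on $\E|G_j(0)|$, the variables $\K^N_i(0)$ are tight. By log-concavity, they have bounded moments of every order. Together with \eqref{E:harge} and Kolmogorov's criterion, this shows that $\K^N$ is tight, and that the supremum of $|\K^N_i|$ over a compact set has bounded moments.

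Let $\K$ be a subsequential limit. Along the subsequence, one-point moments and covariances converge locally uniformly. By \eqref{E:flat} and \eqref{E:harge},
\begin{equation}\label{E:limit}
\E\K_1(x)=-\kappa x^2/2,\qquad\Var\K_1(0)\le C,\qquad\Var(\K_1(x)-\K_1(0))\le|x| .
\end{equation}
By Proposition \ref{P:var}, for each power of two $k$ there is a point $x_k$ with
\begin{equation}\label{E:decor}
\Cov(\K_k(x_k),\K_1(0))\le Ck^{-1/4}.
\end{equation}

\emph{The Gibbs property.} For fixed $j$ and $x$, the gap $\K_j(x)-\K_{j+1}(x)$ is log-concave. By \eqref{E:scaled} it is nonnegative and has positive mean. So it has no atom at $0$, and it is almost surely positive.

We now use the standard argument from \cite{CH14,CH16}. Fix $k$ and $a<b$, and couple so that $\K^N\to\K$ almost surely. Given everything else, the top $k$ lines of $\K^N$ on $[a,b]$ are free bridges reweighted by \eqref{E:weight}, with potential $W_N$ and with $\K^N_{k+1}$ as line $k+1$. Build these free bridges from one family of standard bridges, so that they converge uniformly as $N\to\infty$.

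For every $r>0$, admissibility gives $W_N\to0$ uniformly on $[r,\infty)$ and $W_N\to\infty$ uniformly on $(-\infty,-r]$. So the weight tends to $1$ if the limiting bridges and $\K_{k+1}$ are strictly ordered, and it tends to $0$ if two of them cross. The limiting endpoints are strictly ordered. Hence the first event has positive probability, and touching without crossing has probability zero; see \cite[Section 2]{CH14}. By bounded convergence, the conditional laws converge weakly to the law of non-intersecting bridges above $\K_{k+1}$. The resampling identity therefore passes to the limit against bounded continuous test functions, and $\K$ has the Brownian Gibbs property.

\emph{Identification.} By \eqref{E:limit} and Chebyshev's inequality, Theorem \ref{T:AH} applies. So we may write $\K_i(x)=\mathcal S^\kappa_i(x)+\xi_0+\xi_1x$, with $(\xi_0,\xi_1)$ independent of $\mathcal S^\kappa$. By independence and \eqref{E:limit}, we have $x^2\Var\xi_1\le|x|$ for all $x$. Hence $\xi_1$ is deterministic.

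By \eqref{E:rigid} and the stationarity of $\A$, there are constants $c_k$ such that $\K_k(x_k)-c_k\to\xi_0$ in probability. These variables are log-concave, so the convergence also holds in $L^2$. By \eqref{E:decor},
\[
\Var\xi_0=\Cov(\xi_0,\K_1(0))=\lim_{k\to\infty}\Cov(\K_k(x_k),\K_1(0))\le0 .
\]
So $\xi_0$ is deterministic as well. The first identity in \eqref{E:limit} now gives $\xi_1=0$ and $\xi_0=-\E\mathcal S^\kappa_1(0)$. This identifies every subsequential limit.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}(ii) and Corollary \ref{C:TW}]
It suffices to show that every subsequence has a further subsequence along which the convergence holds for almost every $w\in\mathcal C$. By part (i) and the Hardy--Littlewood maximal inequality, we can choose this further subsequence so that, for almost every $w\in(-1,1)$,
\[
\sup_{0<\rho\le N^{-1/6}}\frac1\rho\int_{w-\rho}^{w+\rho}|\kappa_N-\kappa|\longrightarrow0 .
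\]
If $w$ is also a Lebesgue point of $\kappa$, the same holds with the constant $\kappa(w)$ in place of the function $\kappa$. In the original coordinates, with $y_N=Nw$, Taylor's formula reads
\[
h_1(y_N+z)-h_1(y_N)-zh_1'(y_N)=-\frac1N\int_0^z(z-s)\,\kappa_N(w+s/N)\,ds .
\]
So \eqref{E:flat} holds with the constant $\kappa(w)$. For almost every $w\in\mathcal C$, Theorem \ref{T:local} therefore gives convergence in law and convergence of the variance.
\end{proof}

\appendix

\section{Proofs of the gap comparisons}\label{S:app}

Subtracting consecutive equations in \eqref{E:langevin} gives a closed system for the gaps:
\begin{equation}\label{E:gapdyn}
dG_j=\big[\Delta_\sigma G_j+2P(G_j)-P(G_{j-1})-P(G_{j+1})\big]d\tau+\sqrt{2/\sigma}\,d(B_j-B_{j+1}).
\end{equation}

\begin{proof}[Proof of Lemma \ref{L:mono}]
The conditioning is the limit as $n\to\infty$ of adding the convex $C^2$ penalty $n\,\mathrm{dist}(G_j(x),[s,s'])^3$ to the energy. The penalty replaces $P$ at the site $(j,x)$ by another nonincreasing $C^1$ function. The tilt adds $\theta/\sigma$ to the drift of $G_1(y)$ in the second system.

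Run both dynamics with the same noise and the same initial values at interior points. Let $v$ be the gaps of the second system minus those of the first. Then
\[
\partial_\tau v_j=\Delta_\sigma v_j-2b_jv_j+b_{j-1}v_{j-1}+b_{j+1}v_{j+1}+f_j .
\]
Here $f_j\ge0$ comes from the tilt, $b_0=b_N=0$, and the other $b_j\ge0$ are difference quotients of $-P$, which are locally bounded in $\tau$. All off-diagonal coefficients of this linear system are nonnegative, and so are its initial and boundary values. Hence $v\ge0$ for all $\tau$. Now let $\tau\to\infty$, and then $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:lower}]
Since $\varphi$ is convex, we may condition on $\Lag(x\pm\ell)$ and apply Jensen's inequality at the end. So we assume that the ensemble is defined on $[x-\ell,x+\ell]$. Discretize it, and run \eqref{E:gapdyn} in equilibrium.

Let $Y$ solve the equation for $G_j$ with all $P$ terms removed, using the same noise and the same initial and boundary values. Let $U\ge0$ solve $\partial_\tau U=\Delta_\sigma U+2P(G_j)$ with zero initial and boundary values. Then $Y+U-G_j$ solves the discrete heat equation with zero data and with source $P(G_{j-1})+P(G_{j+1})\ge0$. So $G_j\le Y+U$, and therefore
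\[
Y(x)_-\le G_j(x)_-+U(x).
\]
As $\tau\to\infty$, the Gaussian evolution $Y(x)$ converges, in law and in its moments, to a normal variable with mean $\frac12(g_j(x-\ell)+g_j(x+\ell))$ and variance $\ell$. Also $\E U(x)$ converges to $\sigma\sum_z(\ell-|z-x|)p_j(z)$, where the sum is over the mesh. Take expectations, and let $\tau\to\infty$ and then $\sigma\to0$.
\end{proof}

\begin{thebibliography}{DFW24}
\small
\bibitem[AH23]{AH} A. Aggarwal and J. Huang. Strong characterization for the Airy line ensemble. arXiv:2308.11908.
\bibitem[AH25]{AH2} A. Aggarwal and J. Huang. Edge statistics for lozenge tilings of polygons, II: Airy line ensemble. \emph{Forum Math. Pi} 13, 2025.
\bibitem[Arc26]{6V} \emph{Arctic edge fluctuations of the domain-wall six-vertex model}. arXiv:2612.09921.
\bibitem[BL76]{BL} H. Brascamp and E. Lieb. On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems. \emph{J. Funct. Anal.} 22, 1976.
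\bibitem[CH14]{CH14} I. Corwin and A. Hammond. Brownian Gibbs property for Airy line ensembles. \emph{Invent. Math.} 195, 2014.
\bibitem[CH16]{CH16} I. Corwin and A. Hammond. KPZ line ensemble. \emph{Probab. Theory Related Fields} 166, 2016.
\bibitem[Dar23]{Dar} P. Dario. Upper bounds on the fluctuations for a class of degenerate convex $\nabla\phi$-interface models. arXiv:2302.00547.
\bibitem[DFW24]{DFW} D. Denisov, W. FitzGerald and V. Wachtel. Ordered random walks and the Airy line ensemble. arXiv:2411.17827.
\bibitem[DS26]{DS} D. Dauvergne and F. Syed. Bulk heights of the KPZ line ensemble. arXiv:2602.06876.
\bibitem[DV21]{DV} D. Dauvergne and B. Vir\'ag. Bulk properties of the Airy line ensemble. \emph{Ann. Probab.} 49, 2021.
\bibitem[DW21]{DW} E. Dimitrov and X. Wu. Tightness of $(H,H^{RW})$-Gibbsian line ensembles. arXiv:2108.07484.
\bibitem[FPS04]{FPS} P. Ferrari, M. Pr\"ahofer and H. Spohn. Fluctuations of an atomic ledge bordering a crystalline facet. \emph{Phys. Rev. E} 69, 2004.
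\bibitem[FS97]{FuS} T. Funaki and H. Spohn. Motion by mean curvature from the Ginzburg--Landau $\nabla\phi$ interface model. \emph{Comm. Math. Phys.} 185, 1997.
\bibitem[FS03]{FS} P. Ferrari and H. Spohn. Step fluctuations for a faceted crystal. \emph{J. Stat. Phys.} 113, 2003.
\bibitem[Har04]{Har} G. Harg\'e. A convex/log-concave correlation inequality for Gaussian measure and an application to abstract Wiener spaces. \emph{Probab. Theory Related Fields} 130, 2004.
\bibitem[HS94]{HS} B. Helffer and J. Sj\"ostrand. On the correlation for Kac-like models in the convex case. \emph{J. Stat. Phys.} 74, 1994.
\bibitem[Hua20]{Hua} J. Huang. Edge universality for nonintersecting Brownian bridges. Preprint, 2020.
\bibitem[Lia26]{Lia} Y. Liao. The Airy line ensemble at the edge of uniform alternating sign matrices. arXiv:2609.20603.
\bibitem[LV07]{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30, 2007.
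\bibitem[MP22]{MP} A. Magazinov and R. Peled. Concentration inequalities for log-concave distributions with applications to random surface fluctuations. \emph{Ann. Probab.} 50, 2022.
\bibitem[O'C12]{OC} N. O'Connell. Directed polymers and the quantum Toda lattice. \emph{Ann. Probab.} 40, 2012.
\bibitem[Pr\'e73]{Pre} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34, 1973.
\bibitem[PS02]{PS} M. Pr\"ahofer and H. Spohn. Scale invariance of the PNG droplet and the Airy process. \emph{J. Stat. Phys.} 108, 2002.
\bibitem[QS23]{QS} J. Quastel and S. Sarkar. Convergence of exclusion processes and the KPZ equation to the KPZ fixed point. \emph{J. Amer. Math. Soc.} 36, 2023.
\bibitem[St\'e19]{Ste} J.-M. St\'ephan. Free fermions at the edge of interacting systems. arXiv:1901.02770.
\bibitem[Vir20]{Vir} B. Vir\'ag. The heat and the landscape I. Preprint, 2020.
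\bibitem[Whi80]{Whi} W. Whitt. Uniform conditional stochastic order. \emph{J. Appl. Probab.} 17, 1980.
\bibitem[Wu23]{Wu1} X. Wu. Convergence of the KPZ line ensemble. \emph{Int. Math. Res. Not.}, 2023.
\bibitem[Wu24]{Wu2} X. Wu. Applications of optimal transport to Dyson Brownian motions and beyond. Preprint, 2024.
\end{thebibliography}

\end{document}
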